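\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{a4wide,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label={\upshape(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{org}{Organization}
\newtheorem*{conv}{Conventions and notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\EE}{\mathcal{E}}
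\newcommand{\WW}{\mathcal{W}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\modu}{\mathsf{mod}}
\DeclareMathOperator{\ind}{\mathsf{ind}}
\DeclareMathOperator{\add}{\mathsf{add}}

\title[Middle terms over generically tame artin algebras]
{Mesh reflections and the five-term bound\\ for generically tame artin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study almost split sequences over arbitrary artin algebras. We prove that,
over a generically tame artin algebra, the middle term of an almost split
sequence has at most five indecomposable summands, of which at most four are
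not projective-injective. This is the general form of Brenner's conjecture
proposed by Malicki, de la Pe\~na and Skowro\'nski. We assume neither a ground
field nor any separability. We also show that the non-periodic stable
components of such an algebra have Dynkin, Euclidean or infinite Dynkin type.
The proof compares two inequalities. The first comes from reading meshes as
reflections in a Coxeter group, following Enomoto. The second comes from a
computation of Koszul homology and takes the place of the tame--wild dichotomy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $A$ be an artin algebra and $X$ a nonprojective indecomposable $A$-module.
The number $\alpha(X)$ of indecomposable summands in the middle of the almost
split sequence ending at $X$ measures how the Auslander--Reiten quiver branches
at $X$. It is at most four if $A$ is representation-finite \cite{BB}, and it can
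be arbitrarily large for wild algebras. We determine the bound for tame artin
algebras. In this generality tameness is defined through modules of infinite
length.

\begin{definition}[\cite{CB91,CB92}]
The \emph{endolength} of a module is its length over its endomorphism ring, and
the module is \emph{endofinite} if this number is finite. A module is
\emph{generic} if it is indecomposable, endofinite and not of finite length.
The algebra $A$ is \emph{generically tame} if it has only finitely many generic
modules of each endolength, up to isomorphism.
\end{definition}

Over an algebraically closed field this is tameness in the usual sense
\cite{CB91}, and there Brenner conjectured that $\alpha(X)\leq5$. Malicki, de la
Pe\~na and Skowro\'nski put forward the following general form.

\begin{conjecture}[{\cite[Section~1]{MPS}}]\label{conj}
If $A$ is a generically tame artin algebra, then $\alpha(X)\leq5$ for every
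nonprojective indecomposable module $X$.
\end{conjecture}

The earlier results restrict the position of $X$ or the cycles in $\modu A$.
Liu \cite{Liu} proved $\alpha(X)\leq4$ when $X$ lies on an oriented cycle of the
Auslander--Reiten quiver, and also when $\tau X$ has a projective predecessor
and $X$ has an injective successor. De la Pe\~na and Takane \cite{PT} proved the
bound five over an algebraically closed field when the middle terms are
directing, and for cycle-finite algebras. The closest result is that of
\cite{MPS}, which proves it for all cycle-finite artin algebras.

Conjecture~\ref{conj} does not follow from its algebraically closed case by
extension of scalars. An algebra over $\ZZ/p^2\ZZ$ need not contain a field.
Moreover, a purely inseparable field extension $k(a^{1/p},b^{1/p})$ of degree
$p^2$ is a representation-finite $k$-algebra, but over $\overline k$ it becomes
$\overline k[u,v]/(u^p,v^p)$, which is wild for $p\geq3$. Nor do we know an
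analogue of Drozd's tame--wild theorem for arbitrary artin algebras. We prove
the conjecture without such a theorem.

\begin{theoremi}[{= Theorem~\ref{thm:five}}]\label{thm:A}
Let $A$ be a generically tame artin algebra and $X$ a nonprojective
indecomposable module. Then $\alpha(X)\leq5$. If $\alpha(X)=5$, then exactly one
of the five middle terms is projective-injective.
\end{theoremi}

The bound is attained by the trivial extension of the four subspace algebra.
Theorem~\ref{thm:A} follows from a more uniform statement.

\begin{definition}\label{def:slice}
A \emph{right stable slice} is a finite set
$\Sigma=\{X_1,\ldots,X_s\}\subseteq\ind A$ such that the full subquiver of the
Auslander--Reiten quiver on $\Sigma$ is connected,
$\Sigma\cap\tau^{-1}\Sigma=\varnothing$, and $\tau^{-m}X_i\neq0$ for all $i$ and
all $m\geq0$. Write $\ell$ for length over the base ring, and put
\[
 d_i=\ell(\End_A(X_i)/\rad),\qquad r_{ij}=\ell\Irr(X_i,X_j),\qquad
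 q_\Sigma(x)=\sum_id_ix_i^2-\sum_{i,j}r_{ij}x_ix_j.
\]
The slice is \emph{wild} if $q_\Sigma$ takes a negative value.
\end{definition}

We do not require $\Sigma$ to be convex, rigid or directing, nor to meet every
$\tau$-orbit of its component.

\begin{theoremi}[{= Theorem~\ref{thm:slice}}]\label{thm:B}
Let $A$ be an artin algebra. If $A$ or $A^{\op}$ has a wild right stable slice,
then $A$ has infinitely many generic modules of the same endolength.
\end{theoremi}

This also determines the possible types of the non-periodic stable components
(Corollary~\ref{cor:components}).

We now describe the proof. To a pair of modules $(P,Q)$ admitting a
monomorphism $P\to Q$ we attach two real numbers $\overline e$ and $\overline w$
(Section~\ref{sec:general}). The first measures the deformations of a general
monomorphism $P^n\to Q^n$, per $n^2$. The second bounds the deformations that
are lost on passing to the cokernel. We prove two opposite inequalities.

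\emph{A wild slice gives a pair with $\overline w<\overline e$}
(Theorem~\ref{thm:mesh}). The idea comes from Enomoto's classification of
quotient-closed subcategories over representation-directed algebras
\cite[Section~7 and Appendix~A]{En}. He reads the Auslander--Reiten quiver as a
word in the Coxeter group of the graph of $\tau$-orbits, so that each mesh acts
as a simple reflection. He removes unwanted modules by an ideal quotient, in the
framework of Iyama's $\tau$-categories \cite{Iy}, and controls the difference
between the reflections and the truncated recursion by its sign. We run this
procedure on the class $\gamma=[Q]-[P]$, along the Coxeter word of the slice. For
a suitable $\gamma$, the translate $\tau^{-1}\gamma$ is obtained from $\gamma$ by
adding mesh classes and classes of modules. This comparison survives arbitrary
morphisms in the infinite radical, which is why no directedness is needed.

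\emph{Generic tameness gives $\overline e\leq\overline w$ for every pair}
(Theorem~\ref{thm:tame}). Over an algebraically closed field one would count
parameters in module varieties, as in \cite{Pe}. Instead we show that generic
tameness forces certain rings attached to the generic cokernel to be hereditary.
An Euler characteristic then bounds its deformations.

The space $\EE(g,f)$ below is modeled on the $E$-space of Derksen and Fei
\cite{DF}. Asymptotic generic values of this kind were studied for quivers by
Crawley-Boevey \cite{CB96}. The length estimates in Lemma~\ref{lem:star} are of
the type used in \cite{BB,Liu}.

\begin{org}
Section~\ref{sec:general} defines $\overline e$ and $\overline w$.
Sections~\ref{sec:mesh} and~\ref{sec:tame} prove the two inequalities and are
independent of each other. Section~\ref{sec:applications} deduces
Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{org}

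\begin{conv}
The algebra $A$ is an artin algebra over a commutative artinian ring $R$. Passing
to a block, we assume that $R$ is local, with maximal ideal $\mm$ and residue
field $k$. We write $\modu A$ for the category of right modules of finite length
and $D$ for Matlis duality. Maps are composed from right to left. For variables
$t=(t_1,\ldots,t_N)$, let $R(t)$ be the localization of $R[t]$ at $\mm R[t]$. It
is artinian, local and flat over $R$, with maximal ideal $\mm R(t)$ and residue
field $k(t)$. The symbol $\ell$ denotes length over the base ring in use; it is
preserved by $-\otimes_RR(t)$. We write $\theta^-X$ for the target of the minimal
left almost split map from $X$. Our reference for Auslander--Reiten theory is
\cite{ARS}.
\end{conv}

\section{Asymptotic invariants of general monomorphisms}\label{sec:general}

This section sets up general maps over an artinian base ring and defines the
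numbers to be compared.

\subsection{Specialization of lengths}

\begin{lemma}\label{lem:special}
Let $X$ be a finitely generated $R[t]$-module, and put
$\lambda=\ell(X\otimes_{R[t]}R(t))$.
\begin{enumerate}
\item Let $g\in R[t]$ be irreducible modulo $\mm$, and put $\pp=(\mm,g)$. Then
$\ell(X_\pp/gX_\pp)\geq\lambda$, with equality if $g$ is a nonzerodivisor on
$X_\pp$.
\item For $z\in R^N$, one has $\ell(X/(t-z)X)\geq\lambda$. There is a nonzero
polynomial over $k$ such that equality holds whenever it does not vanish at the
residue of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\ell(\Cok g)-\ell(\Ker g)=\lambda$ for $g$ acting on $X_\pp$.
Indeed, both sides are additive, and they agree on the quotients of $R[t]_\pp$ by
its two prime ideals.

(2) For the inequality, apply (1) to one variable at a time. After inverting an
element outside $\mm R[t]$, the module $X$ has a filtration with $\lambda$
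factors, each a localization of $k[t]$. If this element is a unit at $z$, each
factor contributes at most one to $\ell(X/(t-z)X)$.
\end{proof}

Let $g_1,\ldots,g_N$ generate $\Hom_A(P,Q)$ over $R$. We call $\sum t_ig_i$, a map
of $A\otimes_RR(t)$-modules, the \emph{generic map} from $P$ to $Q$. A property
holds for a \emph{general} map if it holds for $\sum z_ig_i$ whenever the residue
of $z$ avoids some hypersurface. If $k$ is infinite, finitely many such conditions
can be met simultaneously. Consider a map between fixed $R$-modules of finite
length that depends linearly on $z$. By Lemma~\ref{lem:special}(2), the lengths of
its kernel and cokernel are then minimal for general $z$, and the minima are the
values at the generic map.

\subsection{Three invariants and their limits}

For maps $f,f'\colon P\to Q$ and $g\colon U\to V$, put
\begin{align*}
 \EE(g,f)&=\Hom(U,Q)\big/\bigl(\Hom(V,Q)g+f\Hom(U,P)\bigr),\\
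 \WW(f,f')&=\{\,\xi\in\Ext^1(Q,P)\mid f'\xi=0\text{ in }\Ext^1(Q,Q),\
 \xi f=0\text{ in }\Ext^1(P,P)\,\}.
\end{align*}

\begin{definition}\label{def:invariants}
A pair $(P,Q)$ in $\modu A$ is \emph{admissible} if the generic map from $P$ to
$Q$ is injective. In this case let $f,f'\colon P^n\to Q^n$ be generic maps in
disjoint sets of variables $t,t'$. Over $R(t,t')$, put
\[
 e(n)=\ell\,\EE(f',f),\qquad w(n)=\ell\,\WW(f,f'),\qquad
 h(n)=\ell\Hom(\Cok f,\Cok f').
\]
Define $e^\Delta(n)$, $w^\Delta(n)$ and $h^\Delta(n)$ over $R(t)$ by the same
formulas with $f'=f$.
\end{definition}

These numbers do not change when $R$ is replaced by $R(u)$ for a new variable
$u$, so we may compute them with $k$ infinite. Then $e(n)$ and $w(n)$ are the
minima over all pairs $(f,f')$ defined over $R$, and they are attained at general
pairs.

The same holds for $h(n)$ if we restrict to pairs of monomorphisms. Indeed,
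$\Cok f$ has a free presentation $A^b\to A^a$ whose matrix is affine in the
coordinates of $f$. For $C'=\Cok f'$, the length of $\Hom(\Cok f,C')$ is
$(a-b)\ell(C')$ plus the length of the cokernel of $(C')^a\to(C')^b$.
Lemma~\ref{lem:special}(2) applies to this cokernel, and $\ell(C')$ is constant on
monomorphisms. Likewise, the three diagonal values are the minima over the pairs
$(f,f)$ with $f$ injective.

\begin{lemma}\label{lem:limit}
For $v\in\{e,w,h\}$, the sequences $v(n)/n^2$ and $v^\Delta(n)/n^2$ converge to
the same limit $\overline v$.
\end{lemma}

\begin{proof}
We may assume that $k$ is infinite. Put $\overline v=\inf_nv(n)/n^2$. Then
$\overline vn^2\leq v(n)\leq v^\Delta(n)$. Fix $m$, and write $n=am+b$ with
$0\leq b<m$. Choose monomorphisms $f_1,\ldots,f_a\colon P^m\to Q^m$ such that each
pair $(f_i,f_j)$ with $i\neq j$ attains $v(m)$, and a monomorphism
$f_0\colon P^b\to Q^b$. The three invariants are additive in each argument.
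Evaluating at $f_0\oplus\cdots\oplus f_a$ gives
\[
 v^\Delta(n)\leq a(a-1)v(m)+C_m(a+1),
\]
where $C_m$ does not depend on $n$. Hence
$\limsup v^\Delta(n)/n^2\leq v(m)/m^2$ for every $m$.
\end{proof}

\section{Mesh reflections and the inequality for wild slices}\label{sec:mesh}

Here we construct from a wild slice an admissible pair with
$\overline w<\overline e$. Until Theorem~\ref{thm:mesh}, we assume that $k$ is
infinite.

\subsection{General cokernels and mesh classes}

Write each element of the split Grothendieck group $K_0^{\rm sp}(\modu A)$ as
$\beta=[\beta^+]-[\beta^-]$, where the modules $\beta^\pm$ have no common summand.
The \emph{class} of a map $U\to V$ is $[V]-[U]$. For a noninjective indecomposable
$X$, the \emph{mesh class} is
\[
 \kappa_X=[X]-[\theta^-X]+[\tau^{-1}X].
\]
Extend $\ell\Hom(-,-)$ bilinearly. The almost split property gives
\begin{equation}\label{eq:dual}
 \ell\Hom(\kappa_X,\beta)=\ell(\End(X)/\rad)\cdot
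 (\text{coefficient of $[X]$ in $\beta$}).
\end{equation}

\begin{definition}
A \emph{test functor} is an $R$-linear subfunctor $\Psi$ of $\Hom_A(-,C)$ for some
$C\in\modu A$. Let $\psi$ be the additive function with $\psi([Z])=\ell\Psi(Z)$.
For a map $g$, put $c_\Psi(g)=\ell\Cok\Psi(g)$. Let $c_\Psi(\beta)$ be the minimum
of $c_\Psi(g)$ over all maps $g$ of class $\beta$.
\end{definition}

For a map $g$ of class $\beta$, we have
\begin{equation}\label{eq:index}
 c_\Psi(g)=\ell\Ker\Psi(g)-\psi(\beta).
\end{equation}

\begin{lemma}\label{lem:moves}
Let $\Psi$ be a test functor and $\beta\in K_0^{\rm sp}(\modu A)$.
\begin{enumerate}
\item The minimum $c_\Psi(\beta)$ is attained by a map $\beta^-\to\beta^+$.
\item One has $c_\Psi(\beta+[Z])\leq c_\Psi(\beta)$ for every module $Z$.
\item If a noninjective indecomposable $X$ has negative coefficient in $\beta$,
then
\[
 c_\Psi(\beta+\kappa_X)\leq c_\Psi(\beta)-\psi(\kappa_X).
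\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the minimum is attained on
$\Hom(\beta^-\oplus Z,\beta^+\oplus Z)$. A general map $g$ in this space attains
it and has an invertible component $Z\to Z$. Such a map is isomorphic to
$g'\oplus1_Z$, and $c_\Psi(g')=c_\Psi(g)$.

(2) Add the zero map into $Z$.

(3) Let $g=(u,g')\colon X\oplus U\to\beta^+$ attain the minimum, where
$\beta^-=X\oplus U$. Let
$0\to X\xrightarrow{\iota}\theta^-X\xrightarrow{\pi}\tau^{-1}X\to0$ be almost
split. Since $X$ is not a summand of $\beta^+$, we can write $u=u'\iota$. The map
\[
 \widetilde g=\begin{pmatrix}u'&g'\\ \pi&0\end{pmatrix}\colon
 \theta^-X\oplus U\longrightarrow\beta^+\oplus\tau^{-1}X
\]
has class $\beta+\kappa_X$. If $(a,b)\in\Ker\Psi(\widetilde g)$, then
$au'+b\pi=0$ and $ag'=0$. Thus $au=0$ and $a\in\Ker\Psi(g)$. Since $\pi$ is
surjective, $a$ determines $b$. Therefore
$\ell\Ker\Psi(\widetilde g)\leq\ell\Ker\Psi(g)$, and \eqref{eq:index} gives the
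assertion.
\end{proof}

\subsection{The factor category and the Coxeter word of a slice}

Fix a right stable slice $\Sigma=\{X_1,\ldots,X_s\}$, and put
$\kappa_i=\kappa_{X_i}$. The description of the valuations of the
Auslander--Reiten quiver \cite[Section~VII.1]{ARS} gives
\begin{equation}\label{eq:middle}
 [\theta^-X_i]=\sum_j\frac{r_{ij}}{d_j}[X_j]
 +\sum_j\frac{r_{ji}}{d_j}[\tau^{-1}X_j]+[Y_i],
\end{equation}
where the module $Y_i$ has no summand in $\Sigma$. It also shows that
$\tau^{-1}\Sigma$ is a right stable slice with the same numbers $d_i$ and
$r_{ij}$.

As in \cite[Section~5]{En}, we isolate $\Sigma$ by the ideal quotient
\[
 \Ab=(\modu A)/[\add(\ind A\setminus\Sigma)].
\]
The next lemma is a special case of the description of such quotients in
\cite{Iy}.

\begin{lemma}\label{lem:factor}
If $X_i$ occurs $m_i$ times in a module $Z$, then
\[
 \ell\Ab(X_i,Z)-\sum_j\frac{r_{ij}}{d_j}\,\ell\Ab(X_j,Z)=d_im_i.
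\]
Moreover, we can number $\Sigma$ so that $r_{ij}\neq0$ implies $i<j$.
\end{lemma}

\begin{proof}
The left almost split map $\iota$ induces a map
$\Ab(\theta^-X_i,Z)\to\Ab(X_i,Z)$. Its image consists of the radical maps, so it
has colength $d_im_i$. We show that the induced map is injective. Suppose that
$u\iota=ba$, where $a\colon X_i\to Z'$ and $Z'$ has no summand in $\Sigma$. Then
$a=a'\iota$, so $u-ba'$ factors through $\tau^{-1}X_i\notin\Sigma$. Hence $u=0$ in
$\Ab$, and \eqref{eq:middle} gives the formula.

For $Z=\bigoplus_jX_j$, the formula shows that $\ell\Ab(X_i,Z)>\ell\Ab(X_j,Z)$
whenever $r_{ij}\neq0$. This gives the numbering.
\end{proof}

We fix such a numbering and assume from now on that $\Sigma$ is wild. The simple
reflections of its valued graph act on $\ZZ^s$ by $\sigma_jx=x+b_j(x)\alpha_j$,
where $\alpha_j$ is the $j$-th unit vector and
\[
 b_j(x)=\sum_i\frac{r_{ij}+r_{ji}}{d_j}x_i-2x_j,\qquad
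 \sum_jd_jx_jb_j(x)=-2q_\Sigma(x).
\]
The nonnegative matrix $((r_{ij}+r_{ji})/d_j)$ is irreducible, and wildness says
that its largest eigenvalue exceeds $2$. Approximating a Perron--Frobenius
eigenvector, we find an integer vector $x$ with
\begin{equation}\label{eq:fundamental}
 x_j>0\quad\text{and}\quad b_j:=b_j(x)>0\qquad\text{for all }j.
\end{equation}
In particular, $q_\Sigma(x)<0$.

\begin{construction}
For $x$ satisfying \eqref{eq:fundamental}, put
\[
 \gamma_j=x_j-\sum_i\frac{r_{ji}}{d_j}x_i,\qquad
 \gamma=\sum_j\gamma_j[X_j],\qquad
 \gamma^\flat=\gamma+\sum_jb_j[X_j].
\]
We write $\tau^{-1}\gamma=\sum_j\gamma_j[\tau^{-1}X_j]$. Comparing coefficients in
\eqref{eq:middle} gives
\begin{equation}\label{eq:word}
 \tau^{-1}\gamma=\gamma^\flat+\sum_ix_i\kappa_i+\sum_ix_i[Y_i].
\end{equation}
\end{construction}

The mesh classes in \eqref{eq:word} can be added one at a time, in the order of
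the Coxeter word $\sigma_1\cdots\sigma_s$.

\begin{lemma}\label{lem:word}
For every test functor $\Psi$, one has
\[
 c_\Psi(\tau^{-1}\gamma)\leq c_\Psi(\gamma^\flat)-\sum_ix_i\psi(\kappa_i).
\]
\end{lemma}

\begin{proof}
The coefficient of $[X_j]$ in $\gamma^\flat$ is $-x_j+\sum_{i<j}r_{ij}x_i/d_j$.
Its coefficient in $\gamma^\flat+\sum_{i<j}x_i\kappa_i$ is therefore $-x_j$.
Adding $\kappa_j$ raises this coefficient by one. Thus we may apply
Lemma~\ref{lem:moves}(3) $x_j$ times with $X=X_j$, successively for
$j=1,\ldots,s$. Now use \eqref{eq:word} and Lemma~\ref{lem:moves}(2).
\end{proof}

\subsection{Existence of monomorphisms and the inequality}

We apply Lemma~\ref{lem:word} to two test functors. The first produces
monomorphisms.

\begin{lemma}\label{lem:mono}
After replacing $\Sigma$ by $\tau^{-m}\Sigma$ for some $m\geq0$, there is a
monomorphism $\gamma^-\to\gamma^+$.
\end{lemma}

\begin{proof}
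Take $\Psi=\Hom_A(-,DA)$. Then $c_\Psi(g)=\ell\Ker g$ and $\psi(\kappa_i)=0$. Let
$g\colon\gamma^-\to\gamma^+$ attain $c_\Psi(\gamma)$, and suppose that
$\Ker g\neq0$. There is a decomposition $\gamma^-=X_j\oplus U$ with
$\Ker g\not\subseteq U$. The restriction $g|_U$ has class $\gamma+[X_j]$ and a
strictly smaller kernel. Since $b_j\geq1$, Lemmas~\ref{lem:word}
and~\ref{lem:moves}(2) give
\[
 c_\Psi(\tau^{-1}\gamma)\leq c_\Psi(\gamma^\flat)
 \leq c_\Psi(\gamma+[X_j])<c_\Psi(\gamma).
\]
Repeating this with $\tau^{-1}\Sigma,\tau^{-2}\Sigma,\ldots$, we reach the value
zero.
\end{proof}

The second test functor is the part of a cokernel functor that the factor
category does not see.

\begin{proposition}\label{prop:gain}
Put $P=\gamma^-$ and $Q=\gamma^+$. Let $f,f'\colon P\to Q$ be maps with $f$
injective. Then there is a map $g\colon\tau^{-1}P\to\tau^{-1}Q$ with
\[
 \ell\,\EE(g,f)\leq\ell\,\EE(f',f)+q_\Sigma(x).
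\]
\end{proposition}

\begin{proof}
Define
\[
 \Phi=\Hom(-,Q)/f\Hom(-,P),\qquad
 \overline\Phi=\Ab(-,Q)/f\Ab(-,P),\qquad
 \Psi=\Ker(\Phi\twoheadrightarrow\overline\Phi).
\]
Let $\varphi$, $\overline\varphi$ and $\psi=\varphi-\overline\varphi$ be their
length functions. Both $\Phi$ and $\Psi$ are subfunctors of $\Hom(-,\Cok f)$, and
$c_\Phi(g)=\ell\,\EE(g,f)$ for every $g$. By Lemma~\ref{lem:moves}(1), it suffices
to prove $c_\Phi(\tau^{-1}\gamma)\leq c_\Phi(\gamma)+q_\Sigma(x)$.

Since $f$ is injective, $\varphi=\ell\Hom(-,\gamma)$. Hence \eqref{eq:dual} gives
\begin{equation}\label{eq:first}
 \sum_ix_i\varphi(\kappa_i)=\sum_id_ix_i\gamma_i=q_\Sigma(x).
\end{equation}
By Lemma~\ref{lem:factor}, the numbers $u_i=\ell\Ab(X_i,Q)-\ell\Ab(X_i,P)$ solve
the triangular system $u_i-\sum_jr_{ij}u_j/d_j=d_i\gamma_i$. Its unique solution
is $u_i=d_ix_i$. Thus $\overline\varphi([X_i])\geq d_ix_i$. The function
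$\overline\varphi$ vanishes outside $\Sigma$, so \eqref{eq:word} gives
\begin{equation}\label{eq:second}
 \overline\varphi(\gamma)+\sum_ix_i\overline\varphi(\kappa_i)
 =-\sum_jb_j\overline\varphi([X_j])\leq-\sum_jb_jd_jx_j=2q_\Sigma(x).
\end{equation}

Since $\Psi\subseteq\Phi$, equation \eqref{eq:index} gives
$c_\Psi(\gamma)\leq c_\Phi(\gamma)+\overline\varphi(\gamma)$. The functors $\Psi$
and $\Phi$ agree on $\add\tau^{-1}\Sigma$. Using Lemmas~\ref{lem:word}
and~\ref{lem:moves}, and then \eqref{eq:first} and \eqref{eq:second}, we obtain
\begin{align*}
 c_\Phi(\tau^{-1}\gamma)=c_\Psi(\tau^{-1}\gamma)
 &\leq c_\Psi(\gamma)-\sum_ix_i\psi(\kappa_i)\\
 &\leq c_\Phi(\gamma)+\overline\varphi(\gamma)
   +\sum_ix_i\overline\varphi(\kappa_i)-\sum_ix_i\varphi(\kappa_i)
 \leq c_\Phi(\gamma)+q_\Sigma(x).\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{thm:mesh}
Let $A$ be an artin algebra with a wild right stable slice. Then $\modu A$
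contains an admissible pair with $\overline w<\overline e$.
\end{theorem}

\begin{proof}
Suppose first that $k$ is infinite. By Lemma~\ref{lem:mono}, we may assume that
$(P,Q)=(\gamma^-,\gamma^+)$ is admissible. Choose monomorphisms
$f,f'\colon P^n\to Q^n$ with $\ell\,\EE(f',f)=e(n)$. The vector $nx$ also
satisfies \eqref{eq:fundamental}. Hence Proposition~\ref{prop:gain} gives a map
$g\colon\tau^{-1}P^n\to\tau^{-1}Q^n$ with
$\ell\,\EE(g,f)\leq e(n)+n^2q_\Sigma(x)$.

The functor $\tau^{-1}$ is an equivalence of stable categories. Thus
$g=\tau^{-1}f''$ modulo maps factoring through projectives, for some
$f''\colon P^n\to Q^n$. The functorial Auslander--Reiten formula
$D\Ext^1(Z,Z')\cong\underline{\Hom}(\tau^{-1}Z',Z)$ gives
\[
 D\WW(f,f'')\cong
 \frac{\underline{\Hom}(\tau^{-1}P^n,Q^n)}
 {\underline{\Hom}(\tau^{-1}Q^n,Q^n)g+f\,\underline{\Hom}(\tau^{-1}P^n,P^n)}.
\]
This is a quotient of $\EE(g,f)$. Therefore $w(n)\leq e(n)+n^2q_\Sigma(x)$, and
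$\overline w\leq\overline e+q_\Sigma(x)<\overline e$.

If $k$ is finite, extend scalars to $R(u)$. For an indecomposable $X$, the ring
$(\End(X)/\rad)\otimes_kk(u)$ is a finite-dimensional domain, hence a division
ring. It follows that the extension preserves indecomposability and the radical
of each $\Hom$-space. It commutes with $\tau$ and $\Ext^1$. A sequence is almost
split if its class in $\Ext^1(Z,\tau Z)$ is nonzero and annihilated by
$\rad\End(Z)$ \cite[Section~V.2]{ARS}, so almost split sequences are preserved as
well. Thus $\Sigma$ remains a wild right stable slice. The pair constructed above
is extended from a pair in $\modu A$, which is admissible and has the same
invariants.
\end{proof}

\section{The opposite inequality for generically tame algebras}\label{sec:tame}

In this section $k$ is arbitrary. We put $S=R(t)$ and $K=k(t)$, where
$t=(t_1,\ldots,t_N)$. An $A\otimes_RS$-module $M$ of finite length is endofinite as
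an $A$-module, since $S$ maps to $\End_A(M)$.

\subsection{Hereditary rings from endofinite modules}

A \emph{pp-functor} is a functor of the form
\[
 \phi(X)=\{(a(u_1),\ldots,a(u_n))\mid a\in\Hom_A(U,X)\}\subseteq X^n,
\]
where $U\in\modu A$ and $u_1,\ldots,u_n\in U$. It is obtained by taking the kernel
of a matrix over $A$ and then an image. Hence it commutes with direct sums and
with localization. We use two standard facts.

\begin{proposition}[{\cite[Section~4]{CB92}, \cite[Section~4.4]{Pr}}]
\label{prop:endofinite}
Let $M$ be an endofinite module.
\begin{enumerate}
\item It is a direct sum of indecomposable modules, each of endolength at most
that of $M$.
\item Every $\End_A(M)$-submodule of $M^n$ equals $\phi(M)$ for some pp-functor
$\phi$.
\end{enumerate}
\end{proposition}

Generic tameness enters only through the following statement.

\begin{proposition}\label{prop:hereditary}
Suppose that $A$ is generically tame. Let $M$ be an $A\otimes_RS$-module of finite
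length, let $V$ be a composition factor of $M$ over $E=\End_A(M)$, and put
$\Delta=\End_E(V)$. Then $\Delta\otimes_kK$ has global dimension at most one.
\end{proposition}

\begin{proof}
The proof has four steps.

\medskip
\noindent\textbf{Step 1: Reduction to a transcendence degree.}
The simple module $V$ is annihilated by $\mm$, so it is a finite-dimensional
$K$-space, and $\Delta\subseteq\End_K(V)$. By Kaplansky's theorem on PI rings, the
division ring $\Delta$ is finite-dimensional over its center $Z$. The field $Z$
embeds in a residue field of the commutative algebra $KZ\subseteq\End_K(V)$, so it
is finitely generated over $k$.

Suppose that $Z$ has transcendence degree at most one over $k$. Then
$Z\otimes_kK$ is finite over $K$ or over a localization of $K[\delta]$, so its
Krull dimension is at most one. It is regular, being a localization of $Z[t]$.
Since $\Delta$ is separable over $Z$, the ring
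$\Delta\otimes_kK=\Delta\otimes_Z(Z\otimes_kK)$ has global dimension at most one.
We may therefore assume that there are algebraically independent
$\delta_1,\delta_2\in Z$, and derive a contradiction.

\medskip
\noindent\textbf{Step 2: Specialization along hypersurfaces.}
Write $V=M_1/M_0$ for $E$-submodules $M_0\subseteq M_1$ of $M$. By
Proposition~\ref{prop:endofinite}(2), there are pp-functors with $\phi_i(M)=M_i$
for $i=0,1$. There are also pp-functors $\Gamma_1,\Gamma_2$ such that
$\Gamma_j(M)$ is the preimage in $M_1^2$ of the graph of $\delta_j$.

Choose a finitely generated $A\otimes_RR[t]$-submodule $\mathbb M\subseteq M$ that
generates $M$ over $S$. Invert an element $a\in R[t]\setminus\mm R[t]$, and put
$\mathcal O=k[t][1/a]$. For a suitable $a$, we have
$\phi_0(\mathbb M)\subseteq\phi_1(\mathbb M)$, the quotient
$\mathbb V=\phi_1(\mathbb M)/\phi_0(\mathbb M)$ is a free $\mathcal O$-module, and
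$\Gamma_j(\mathbb M)$ is the preimage of the graph of an endomorphism $\delta_j$ of
$\mathbb V$.

Let $\pp$ be a prime of height one in $\mathcal O$, with residue field
$\kappa(\pp)$, and let $g\in R[t]$ lift an irreducible polynomial generating $\pp$.
Localize at $(\mm,g)$ and put $M[\pp]=\mathbb M_{(\mm,g)}/g\mathbb M_{(\mm,g)}$.
The computation of our four functors on $\mathbb M$ involves finitely many
kernels, images and cokernels. These are finitely generated modules, with finitely
many associated primes. So for all but finitely many $\pp$, the element $g$ is a
nonzerodivisor on their localizations and on $\mathbb M_{(\mm,g)}$. Call such a
prime \emph{good}. For good $\pp$, the four functors commute with reduction modulo
$g$. Thus
\[
 \phi_1(M[\pp])/\phi_0(M[\pp])=\mathbb V\otimes_{\mathcal O}\kappa(\pp),
\]
and $\Gamma_j(M[\pp])$ defines the endomorphism $\delta_j\otimes1$. By
Lemma~\ref{lem:special}(1), the endolength of $M[\pp]$ is at most $\ell(M)$.

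\medskip
\noindent\textbf{Step 3: Choice of the hypersurfaces.}
The algebra $\mathcal O[\delta_1,\delta_2]\subseteq\End_{\mathcal O}(\mathbb V)$ is
commutative, finite and torsion-free over $\mathcal O$. Let $\mathcal O'$ be its
quotient by a minimal prime. This is a domain and a finite extension of
$\mathcal O$. It contains $k[\delta_1,\delta_2]$, because a nonzero polynomial in
$\delta_1,\delta_2$ acts invertibly on $V$.

Let $\pi$ run over the monic irreducible polynomials in one variable over $k$;
there are infinitely many. By Chevalley's theorem, for all but finitely many
$\pi$, some prime $\qq$ of $\mathcal O'$ lies over the prime $(\pi(\delta_1))$ of
$k[\delta_1,\delta_2]$. We take $\qq$ minimal with this property. Then $\qq$ has
height one, and so does $\pp=\qq\cap\mathcal O$. Distinct $\pi$ give distinct
$\qq$, and only finitely many $\qq$ lie over each $\pp$. Hence $\pp$ is good for
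infinitely many $\pi$.

Fix such a $\pi$. The module $\mathbb V$ is faithful over
$\mathcal O[\delta_1,\delta_2]$, so $\qq$ lies in the support of the
finite-dimensional space $\mathbb V\otimes\kappa(\pp)$. This space therefore
contains a vector $v$ whose annihilator in $k[\delta_1,\delta_2]$ is exactly
$(\pi(\delta_1))$.

\medskip
\noindent\textbf{Step 4: Infinitely many generic modules.}
Decompose $M[\pp]$ by Proposition~\ref{prop:endofinite}(1). For each
indecomposable summand $G$, the functors $\Gamma_j$ define $\End_A(G)$-linear
operators $\delta_j$ on $V(G)=\phi_1(G)/\phi_0(G)$. They depend only on the
isomorphism class of $G$. The space $\mathbb V\otimes\kappa(\pp)$ is the direct sum
of the $V(G)$. The annihilator of $v$ is prime, and it is the intersection of the
annihilators of the finitely many nonzero components of $v$. Hence one component,
lying in $V(G_\pi)$ say, has annihilator $(\pi(\delta_1))$.

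This component generates an infinite-dimensional $k$-space under $\delta_2$. Thus
$G_\pi$ is not of finite length. It is a generic module of endolength at most
$\ell(M)$, and $\pi(\delta_1)$ has a nonzero kernel on $V(G_\pi)$. For a fixed
endofinite $G$, the kernels of the various $\pi(\delta_1)$ on $V(G)$ are
independent $\End_A(G)$-submodules, so only finitely many are nonzero. The $G_\pi$
therefore fall into infinitely many isomorphism classes. This contradicts generic
tameness.
\end{proof}

\subsection{An Euler characteristic}

Put $T=S\otimes_RS$. It is a localization of $R[t,t']$, where $t_i=t_i\otimes1$
and $t_i'=1\otimes t_i$, and it has the further localization $L=R(t,t')$. For a
finitely generated $T$-module $B$, let $H_p(B)$ be the Koszul homology with
respect to $t_1-t_1',\ldots,t_N-t_N'$. It has finite length over $T/(t-t')=S$.

\begin{proposition}\label{prop:euler}
Suppose that $A$ is generically tame. Let $M$ be a right and $M'$ a left
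$A\otimes_RS$-module, both of finite length. Then the $T$-module
$B=M\otimes_AM'$ satisfies
\[
 \ell H_1(B)=\ell H_0(B)-\ell(B\otimes_TL).
\]
\end{proposition}

\begin{proof}
Put $E=\End_A(M)$ and $\overline T=T/\mm T=K\otimes_kK$. Choose a surjection
$(A\otimes_RS)^a\to M'$. It makes $B$ a quotient of $M^a\otimes_RS$ as an
$(E,S)$-bimodule. A composition series of the $E$-module $M^a$ thus induces a
finite filtration of $B$ by subbimodules, and these are $T$-submodules. Each
factor $Y$ is a quotient of $V\otimes_kK$ for a composition factor $V$.

As an $E$-module, $Y$ is a direct sum of copies of $V$. Hence
$Y\cong V\otimes_\Delta X$, where $\Delta=\End_E(V)$ and $X=\Hom_E(V,Y)$ is a
module over $\Lambda=\Delta\otimes_kK$. By Proposition~\ref{prop:hereditary}, $X$
has a projective resolution of length at most one. The functor $V\otimes_\Delta-$
is exact, and it sends $\Lambda$ to the free $\overline T$-module $V\otimes_kK$.
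Therefore $Y$ has projective dimension at most one over the noetherian domain
$\overline T$.

The sequence $t-t'$ is regular on $\overline T$, with quotient $K$. So a
projective $\overline T$-module of finite rank $r$ has $H_0$ of length $r$ and no
higher homology. It follows that $H_p(Y)=0$ for $p\geq2$ and
\[
 \ell H_0(Y)-\ell H_1(Y)=\operatorname{rank}Y=\ell(Y\otimes_TL).
\]
The long exact homology sequences transfer both properties to $B$.
\end{proof}

\subsection{Deformations of the generic cokernel}

\begin{theorem}\label{thm:tame}
Suppose that $A$ is generically tame. Every admissible pair in $\modu A$ or in
$\modu A^{\op}$ satisfies
\[
 e^\Delta(n)-w^\Delta(n)\leq h^\Delta(n)-h(n)\qquad(n\geq1).
\]
In particular, $\overline e\leq\overline w$.
\end{theorem}

\begin{proof}
The conclusion of Proposition~\ref{prop:euler} is symmetric in the two tensor
factors, and we use nothing else about $A$. So it suffices to treat right modules.
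Replacing $(P,Q)$ by $(P^n,Q^n)$, we may take $n=1$. Let $f=\sum t_ig_i$ be the
generic map, with exact sequence
\[
 0\longrightarrow P_S\xrightarrow{\ f\ }Q_S\xrightarrow{\ p\ }M\longrightarrow0,
\]
where $P_S=P\otimes_RS$ and $Q_S=Q\otimes_RS$. Unadorned $\Hom$ and $\End$ are
taken over $A\otimes_RS$. Put
\[
 F=\{\,g\in\Hom(P_S,Q_S)\mid pg\in\Hom(Q_S,M)f\,\}.
\]
We estimate the colength of $F$ from both sides.

\medskip
\noindent\textbf{Step 1: The colength is at least $e^\Delta(1)-w^\Delta(1)$.}
The submodule $F_0=\End(Q_S)f+f\End(P_S)$ of $F$ has colength $e^\Delta(1)$ in
$\Hom(P_S,Q_S)$. Let $F_1$ consist of the maps $v\colon Q_S\to M$ such that $vf=pg$
for some $g$. The assignment $v\mapsto g$ induces a surjection
$F_1/p\End(Q_S)\to F/F_0$. On the other hand, the connecting map
$\Hom(Q_S,M)\to\Ext^1(Q_S,P_S)$ has kernel $p\End(Q_S)$ and sends $F_1$ into
$\WW(f,f)$. Hence $\ell(F/F_0)\leq w^\Delta(1)$.

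\medskip
\noindent\textbf{Step 2: The colength is at most $\ell H_1(B)$.}
Here $B=M\otimes_AM'$, where $M'$ is the Matlis dual of $M$ over $S$. The Matlis
dual of $B$, taken with respect to the second action of $S$, is $\End_A(M)$. The
dual of the Koszul complex of $B$ is the Koszul cochain complex of $\End_A(M)$ for
the operators $u\mapsto ut_i-t_iu$. Its first cohomology $H^1$ therefore has length
$\ell H_1(B)$.

Each $c=(c_1,\ldots,c_N)\in S^N$ gives a cocycle $(c_i1_M)_i$. This defines an
$S$-linear map $S^N\to H^1$. Suppose that $c$ lies in its kernel, so that
$ut_i-t_iu=c_i$ for some $u\in\End_A(M)$ and all $i$. Put
$\partial=\sum c_i\,\partial/\partial t_i$. Then $ua-au=\partial(a)$ for all
$a\in S$, because both sides are $R$-linear derivations agreeing on the $t_i$.
Consequently,
\[
 v=p\circ(1_Q\otimes\partial)-u\circ p\colon Q_S\longrightarrow M
\]
is $A\otimes_RS$-linear. Since
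$(1_Q\otimes\partial)f=f(1_P\otimes\partial)+\sum c_ig_i$, we get
$vf=p\sum c_ig_i$. Thus $\sum c_ig_i\in F$. The $g_i$ generate $\Hom(P_S,Q_S)$, so
the colength of $F$ is at most $\ell H^1$.

\medskip
\noindent\textbf{Step 3: Comparison.}
The module $H_0(B)=M\otimes_{A\otimes S}M'$ is dual to $\End(M)$, so it has length
$h^\Delta(1)$. Similarly, $B\otimes_TL$ is dual over $L$ to $\Hom(\Cok f,\Cok f')$,
where $f'=\sum t_i'g_i$. So it has length $h(1)$. Steps~1 and~2 and
Proposition~\ref{prop:euler} give the stated inequality. Dividing by $n^2$ and
using Lemma~\ref{lem:limit}, we obtain
$\overline e-\overline w\leq\overline h-\overline h=0$.
\end{proof}

\section{Middle terms and stable components}\label{sec:applications}

We combine the two inequalities and then look for wild slices.

\begin{theorem}\label{thm:slice}
If $A$ or $A^{\op}$ has a wild right stable slice, then $A$ is not generically
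tame.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:mesh} gives an admissible pair over $A$ or $A^{\op}$ with
$\overline w<\overline e$. By Theorem~\ref{thm:tame}, this is impossible if $A$ is
generically tame.
\end{proof}

\subsection{Five middle terms produce a wild slice}

\begin{lemma}\label{lem:star}
Suppose that the middle term of an almost split sequence has a direct summand
$Y_1\oplus\cdots\oplus Y_5$, where each $Y_i$ is indecomposable and not
projective-injective. Then $A$ or $A^{\op}$ has a wild right stable slice.
\end{lemma}

\begin{proof}
A \emph{star} is a tuple $(X;Y_1,\ldots,Y_5)$ of indecomposable modules such that
$X$ is noninjective and $\bigoplus_iY_i$ is a summand of $\theta^-X$. Put
$x_m=\ell(\tau^{-m}X)$ and $y_{i,m}=\ell(\tau^{-m}Y_i)$. Then
$\sum_iy_{i,0}\leq x_0+x_1$. If $Y_i$ is projective, then $y_{i,0}>x_0$. If it is
injective, then $y_{i,0}>x_1$. If it is noninjective, then
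$y_{i,0}+y_{i,1}\geq x_1$. Call the star \emph{growing} if $x_0\leq x_1$ and no
$Y_i$ is injective.

\medskip
\noindent\textbf{Step 1: Translation of a star.}
Suppose that no $Y_i$ is injective, and that $x_0\leq x_1$ or $Y_1$ is projective.
We claim that
\[
 \sum_{i\neq j}y_{i,1}>2x_1\qquad\text{for every }j.
\]
If $x_0\leq x_1$, then $\sum_{i\neq j}y_{i,0}<2x_1$, and we add the four
inequalities $y_{i,1}\geq x_1-y_{i,0}$. If $Y_1$ is projective, then
$y_{2,0}+\cdots+y_{5,0}<x_1$, and we add these inequalities for three indices
outside $\{1,j\}$.

The module $\bigoplus_i\tau^{-1}Y_i$ is a summand of $\theta^-\tau^{-1}X$, and it
is longer than $\tau^{-1}X$. Hence $\tau^{-1}X$ is noninjective, and
\begin{equation}\label{eq:growth}
 x_2\geq\sum_iy_{i,1}-x_1>x_1+y_{j,1}\qquad\text{for every }j.
\end{equation}
In particular, no $\tau^{-1}Y_j$ is injective. Thus the translate of the star by
$\tau^{-1}$ is a growing star.

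\medskip
\noindent\textbf{Step 2: Existence of a growing star.}
Consider the star given by the hypothesis. Suppose that some $Y_i$, say $Y_1$, is
projective. Then $Y_1$ is noninjective by assumption, and the other $Y_i$ are
noninjective because $y_{i,0}<x_1$. So Step~1 applies. If some $Y_i$ is injective,
we use the dual sequence over $A^{\op}$. If no $Y_i$ is projective or injective,
then the star or its dual is growing. In all cases we obtain, over $A$ or
$A^{\op}$, a growing star $(X;Y_1,\ldots,Y_5)$. By Step~1, all its translates by
$\tau^{-m}$ with $m\geq0$ are growing stars.

\medskip
\noindent\textbf{Step 3: The slice.}
Let $\Sigma$ consist of $\tau^{-1}X$ and the $\tau^{-1}Y_i$. We must check that
$\Sigma\cap\tau^{-1}\Sigma=\varnothing$. For $i\neq j$, the other three indices
satisfy $\sum_ly_{l,1}\geq3x_1-\sum_ly_{l,0}>x_1$. Hence $x_2>y_{i,1}+y_{j,1}$.
Together with \eqref{eq:growth}, this gives
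\[
 y_{i,2}\geq x_2-y_{i,1}>\max\{x_1,y_{j,1}\}\qquad(j\neq i).
\]
By \eqref{eq:growth}, the module $\tau^{-2}X$ is longer than every member of
$\Sigma$. The only coincidence left to exclude is
$\tau^{-2}Y_i\cong\tau^{-1}Y_i$. Applying the last display to all translates gives
$y_{i,m+1}>x_m$ for $m\geq1$, and these $x_m$ increase strictly. So $Y_i$ is not
$\tau$-periodic, and $\Sigma$ is a right stable slice.

Give $\tau^{-1}X$ the index $0$. For the other members of $\Sigma$, put
$a_j=r_{0j}/d_j$. Then $\sum_ja_j\geq5$ and $r_{0j}\geq d_0$. Evaluating $q_\Sigma$
at the vector with entries $2$ and $a_j$, we get at most
\[
 4d_0+\sum_jd_ja_j^2-2\sum_jr_{0j}a_j=4d_0-\sum_jr_{0j}a_j\leq-d_0<0.
\]
Thus $\Sigma$ is wild.
\end{proof}

\begin{theorem}\label{thm:five}
Let $A$ be a generically tame artin algebra, and let
\[
 0\longrightarrow\tau X\longrightarrow Y_1\oplus\cdots\oplus Y_r
 \longrightarrow X\longrightarrow0
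\]
be an almost split sequence with each $Y_i$ indecomposable. Then $r\leq5$. If
$r=5$, then exactly one $Y_i$ is projective-injective.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:star} and Theorem~\ref{thm:slice}, at most four of the $Y_i$ are
not projective-injective. A projective-injective $Y_i$ is longer than both end
terms, so there is at most one.
\end{proof}

\subsection{Types of non-periodic stable components}

By Zhang's theorem \cite{Zh}, a component of the stable Auslander--Reiten quiver of
an artin algebra that contains no $\tau$-periodic module is isomorphic to
$\ZZ\Omega$ for a locally finite valued quiver $\Omega$ without oriented cycles.

\begin{corollary}\label{cor:components}
Let $A$ be a generically tame artin algebra, and let $\ZZ\Omega$ be such a
component. Then the valued graph underlying $\Omega$ is a Dynkin diagram, a
Euclidean diagram, or one of $A_\infty$, $B_\infty$, $C_\infty$, $D_\infty$,
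$A_\infty^\infty$.
\end{corollary}

\begin{proof}
Every finite connected full subquiver of a copy of $\Omega$ in $\ZZ\Omega$ is a
right stable slice. By Theorem~\ref{thm:slice}, its quadratic form is positive
semidefinite, so its graph is Dynkin or Euclidean. This settles the case of finite
$\Omega$. If $\Omega$ is infinite, each such subgraph is properly contained in
another one, so it is Dynkin. The infinite connected valued graphs with this
property are the five listed ones; see \cite{HPR}.
\end{proof}

\begin{remark}
Corollary~\ref{cor:components} is a necessary condition, and we do not claim that
every listed type occurs. We also do not prove that an artin algebra with a wild
right stable slice has a generic module whose endomorphism ring satisfies no
polynomial identity, that is, that it is generically wild in the sense of
\cite{CB92}.
\end{remark}

\begin{thebibliography}{CB96}

\bibitem[ARS]{ARS}
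M.~Auslander, I.~Reiten, S.~O.~Smal\o,
\emph{Representation Theory of Artin Algebras},
Cambridge Stud. Adv. Math. 36, Cambridge Univ. Press, 1995.

\bibitem[BB]{BB}
R.~Bautista, S.~Brenner,
\emph{On the number of terms in the middle of an almost split sequence},
Lecture Notes in Math. 903, Springer, 1981, 1--8.

\bibitem[CB91]{CB91}
W.~Crawley-Boevey, \emph{Tame algebras and generic modules},
Proc. London Math. Soc. (3) 63 (1991), 241--265.

\bibitem[CB92]{CB92}
W.~Crawley-Boevey, \emph{Modules of finite length over their endomorphism rings},
London Math. Soc. Lecture Note Ser. 168, Cambridge Univ. Press, 1992, 127--184.

\bibitem[CB96]{CB96}
W.~Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general
representation of a quiver}, Trans. Amer. Math. Soc. 348 (1996), 1909--1919.

\bibitem[DF]{DF}
H.~Derksen, J.~Fei, \emph{General presentations of algebras},
Adv. Math. 278 (2015), 210--237.

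\bibitem[En]{En}
H.~Enomoto, \emph{An equidistribution conjecture for quotient-closed and
submodule-closed subcategories}, arXiv:2608.18024.

\bibitem[HPR]{HPR}
D.~Happel, U.~Preiser, C.~M.~Ringel, \emph{Vinberg's characterization of Dynkin
diagrams using subadditive functions with application to DTr-periodic modules},
Lecture Notes in Math. 832, Springer, 1980, 280--294.

\bibitem[Iy]{Iy}
O.~Iyama, \emph{$\tau$-categories II: Nakayama pairs and rejective subcategories},
Algebr. Represent. Theory 8 (2005), 449--477.

\bibitem[Liu]{Liu}
S.~Liu, \emph{Almost split sequences for non-regular modules},
Fund. Math. 143 (1993), 183--190.

\bibitem[MPS]{MPS}
P.~Malicki, J.~A.~de la Pe\~na, A.~Skowro\'nski, \emph{On the number of terms in the
middle of almost split sequences over cycle-finite artin algebras},
Cent. Eur. J. Math. 12 (2014), 39--45; arXiv:1302.2497.

\bibitem[Pe]{Pe}
J.~A.~de la Pe\~na, \emph{On the dimension of the module-varieties of tame and wild
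algebras}, Comm. Algebra 19 (1991), 1795--1807.

\bibitem[PT]{PT}
J.~A.~de la Pe\~na, M.~Takane, \emph{On the number of terms in the middle of almost
split sequences over tame algebras}, Trans. Amer. Math. Soc. 351 (1999), 3857--3868.

\bibitem[Pr]{Pr}
M.~Prest, \emph{Purity, Spectra and Localisation},
Encyclopedia Math. Appl. 121, Cambridge Univ. Press, 2009.

\bibitem[Zh]{Zh}
Y.~Zhang, \emph{The structure of stable components},
Canad. J. Math. 43 (1991), 652--672.

\end{thebibliography}
\end{document}
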